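\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\PP}{\mathfrak{P}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title{On the regular branches of $p$-adic $L$-functions for Hecke characters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that for every newform $f$ of weight $k\ge2$ there is an $\eta>0$
such that, for all large $p$ and at every prime above $p$, at least $p^{\eta}$
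of the values of $L(f,s)$ at $s=1$ twisted by characters modulo $p$ have unit
algebraic part. At an ordinary prime this gives $p^{\eta}$ branches of the
cyclotomic $p$-adic $L$-function with $\mu=\lambda=0$. For $k\ge3$ we obtain
$\sqrt p/3k$ branches if twists by characters modulo the level are allowed. No
twist is needed in level one, or for the powers of the Hecke character of
$y^2=x^3+1$. We apply this to the Galois cohomology groups in the Tamagawa
number conjecture for the Hecke characters $\varphi^a\overline{\varphi}^b$ of a
CM elliptic curve.
\end{abstract}

\section{Introduction}

Let $E$ be an elliptic curve over an imaginary quadratic field $K$ with CM by
$\Oo_K$, and let $\varphi$ be its Hecke character. The Tamagawa number
conjecture relates the non-critical $L$-values of
$\varphi^a\overline{\varphi}^b$ to the Galois cohomology of its Tate twists. A
weak form of its $p$-part was obtained by Kings \cite{Ki} for $\varphi$, and by
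Bars \cite{Ba} for more general $(a,b)$, using the elements of Deninger
\cite{De} and the main conjecture of Rubin \cite{Ru}. Both results leave a group
$H^2$ uncontrolled, and \cite{Ba} deals with it for all twists by assuming that
$p$ is regular for $K(E[p])$.

For split $p$, the twists in one class modulo $p-1$ are governed by one branch
of the cyclotomic $p$-adic $L$-function of a newform of weight $|a-b|+1$. The
basic question on these $p-1$ branches is how divisible they are by $p$. One
expects $\mu=0$ on each of them, as Ferrero and Washington \cite{FW} proved for
Dirichlet characters, and one expects most of them to be units. We call a branch
regular if it is a unit.

The recent results on this question concern weight two. He and Yan \cite{HY}
prove $\mu=0$ for $p=2,3$ in the residually irreducible case, and reduce the
other primes to a conjecture on the distribution of cusps. Geng and Zhai
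\cite{GZ} prove $\mu=0$ on the trivial branch for an elliptic curve over $\Q$
and almost all $p$, and they also study the other branches. Pa\c{s}ol and
\c{T}urca\c{s} \cite{PT} bound an average of $\mu$ over Galois orbits. In any
weight, Ash and Stevens \cite{AS} study the existence of a Dirichlet twist with
unit $L$-value, but there the conductor is free to vary. In weight $k\ge3$ we
know of no earlier lower bound growing with $p$ for the number of regular
branches, or for the number of branches with $\mu=0$.

Our main results are Theorems \ref{A} and \ref{B}. The first gives, for a fixed
newform of weight $k\ge2$ with Hecke field of degree $d$ and all large $p$, at
least $p^{\eta}$ regular branches of each parity, where $\eta=(8dk)^{-3}$. The
second gives $\sqrt p/3k$ regular branches for $k\ge3$, whatever the Hecke
field, but in general it counts them over a fixed finite set of Dirichlet
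twists. The consequences for $\varphi^a\overline{\varphi}^b$ are in Theorem
\ref{C}. In the last section we give examples where no twist is needed.

These results fall well short of the theorem one would like, namely $\mu=0$ on
every branch for every $p$. We do not prove it, and our methods give no
information on a branch prescribed in advance.

For Theorem \ref{A} we read the number of regular branches as the rank of a
matrix modulo $p$, and compare it with the rank in characteristic zero through
the size of a minor. Such size arguments go back at least to the work of Carlitz
\cite{Ca} on Maillet's determinant, and size is also the tool in
\cite{GZ}. In weight $k\ge3$ the natural matrix has entries which are too
large. We replace it by a congruent matrix of values of the Eichler integral at
rational numbers with small denominator. The identity behind this step is the
quantum modularity of additive twists, see \cite{No}. For Theorem \ref{B} we
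apply the Wronskian argument of Brownawell--Masser \cite{BM} and Voloch
\cite{Vo} to the three term relation of Manin \cite{Ma}, and we find that a
modular symbol with few monomials is a boundary symbol.

\section{The modular symbol associated to a newform}

Let $f=\sum a_ne(nz)$, where $e(z)=e^{2\pi iz}$, be a normalized newform of
weight $k\ge2$, level $N$ and character $\chi$. Put $w=k-2$,
$F=\Q(a_n:n\ge1)$ and $d=[F:\Q]$. The example to keep in mind is
$\sum_{\mathfrak a}\psi(\mathfrak a)e(N\mathfrak a\cdot z)$ for a primitive
Hecke character $\psi$ of type $(k-1,0)$ of an imaginary quadratic field.

We take $\Qb\subset\C$. Throughout, $p\nmid 2N$ is a prime and $\PP$ is any
place of $\Qb$ above $p$, with residue field $\F$. Let $\omega$ be the Dirichlet
character modulo $p$ with $\omega(b)\equiv b\pmod\PP$. Implied constants, and
the meaning of ``$p$ large'', depend on the forms under consideration but not on
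$p$ or $\PP$.

Write $\Gamma=SL_2(\Z)$, and write $V_n(A)$ for the homogeneous polynomials of
degree $n$ in $X,Y$ over a ring $A$. An integer matrix
$\gamma=\mat{a}{b}{c}{d'}$ acts by $P|\gamma=P(aX+bY,cX+d'Y)$. For a cusp form
$h$ of weight $k$, a path $D=\{r,r'\}$ between cusps and $P\in V_w(\Z)$, put
$$\langle h,D,P\rangle=\int_r^{r'}h(z)P(z,1)\,dz .$$
Then
\begin{equation}\label{equiv}
\langle h,\gamma D,P\rangle=\langle h|_k\gamma,D,P|\gamma\rangle
\qquad(\gamma\in\Gamma).
\end{equation}
By continued fractions, every path is a sum of Farey edges
$\gamma\{0,\infty\}$ with $\gamma\in\Gamma$. So if $h$ is a form on a congruence
subgroup, the numbers $\langle h|_k\gamma,D,P\rangle$ generate a finitely
generated abelian group.

Let $\iota=\mat{-1}{0}{0}{1}$. By the theorem of Manin and Shimura
\cite{Ma,Sh} there are periods $\Omega^{\pm}\in\C^*$ such that
$$\Phi^{\pm}(D,P):=\frac{\langle f,D,P\rangle\pm\langle f,\iota D,P|\iota\rangle}
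{2\Omega^{\pm}}\in\Oo_F$$
for all $D$ and all $P\in V_w(\Z)$. We fix them independently of $p$. For
$\gamma\in\Gamma_0(N)$ with lower right entry $d'$ we have
\begin{equation}\label{gamma0}
\Phi^{\pm}(\gamma D,P)=\chi(d')\,\Phi^{\pm}(D,P|\gamma).
\end{equation}

Put $s^{\pm}(b)=\Phi^{\pm}(\{b/p,\infty\},Y^w)$. It depends only on $b$ modulo
$p$, and $s^{\pm}(-b)=\pm s^{\pm}(b)$. For $j\in\Z/(p-1)$ and $\pm=(-1)^j$ define
$$\Lambda_j(f)=\sum_{b=1}^{p-1}\omega^j(b)s^{\pm}(b)
=\frac1{\Omega^{\pm}}\sum_{b=1}^{p-1}\omega^j(b)\int_{b/p}^{\infty}f(z)\,dz .$$
For $j\ne0$ this is the algebraic part of a twisted $L$-value,
\begin{equation}\label{birch}
\Lambda_j(f)=\frac{i\,\tau(\omega^j)L(f,\omega^{-j},1)}{2\pi\,\Omega^{\pm}},
\end{equation}
where $\tau$ denotes the Gauss sum.

\begin{definition}
We say that $j\in\Z/(p-1)$ is regular for $(f,\PP)$ if
$\Lambda_j(f)\not\equiv0\pmod\PP$. We denote by $R(f)$ the set of regular $j$,
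and by $R^{\pm}(f)$ the subset where $(-1)^j=\pm1$.
\end{definition}

For large $p$ these sets do not depend on the choice of periods. Fourier
inversion gives
\begin{equation}\label{fourier}
s^{\pm}(b)\equiv-\sum_{j\in R^{\pm}(f)}\Lambda_j(f)\,b^{-j}\pmod\PP
\qquad(p\nmid b).
\end{equation}We shall need two estimates.

\begin{lem}\label{height}
Let $b$ and $c\ge1$ be coprime integers. Every conjugate of
$\Phi^{\pm}(\{b/c,\infty\},(cX-bY)^w)$ is $O(c^w\log2c)$.
\end{lem}
\begin{proof}
Since $\Gamma_1(N)$ has finite index in $\Gamma$, (\ref{gamma0}) shows that for
$\gamma\in\Gamma$ every conjugate of $\Phi^{\pm}(\gamma\{0,\infty\},P)$ is
bounded by a constant times the largest coefficient of $P|\gamma$. The path
$\{b/c,\infty\}$ is a sum of $O(\log2c)$ edges $\gamma\{0,\infty\}$, where the
columns $(u,v)$ of $\gamma$ are, up to sign, convergents $u/v$ of $b/c$,
starting with $1/0$. All of these satisfy $|cu-bv|\le c$. So the coefficients of
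$(cX-bY)^w|\gamma$ are $O(c^w)$.
\end{proof}

\begin{lem}\label{minor}
Let $A$ be a matrix over $\Oo_F$ of rank at least $r$, and suppose that all
conjugates of its entries have absolute value at most $B$. If
$(rB)^{2d}\le p$, then $A$ has rank at least $r/2$ modulo $\PP$.
\end{lem}
\begin{proof}
Let $t$ be the rank modulo $\PP$; we may assume $t\le r$. Take a non-zero
$r\times r$ minor. By the theory of elementary divisors it is divisible by
$(\PP\cap\Oo_F)^{r-t}$, so its norm has absolute value at least $p^{r-t}$. This
absolute value is also at most $(rB)^{rd}\le p^{r/2}$.
\end{proof}

\section{The comparison with the Eichler integral}

In this section $k\ge3$. We fix a sign and omit it from $\Phi$, $s$ and
$\Omega$. For a positive multiple $c$ of $N$ prime to $p$, put
$$G(c)=\Phi(\{-p/c,\infty\},(cX+pY)^w)\in\Oo_F .$$
By Lemma \ref{height} its size is bounded in terms of $c$ alone. Modulo $p$ it
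determines a value of $s$.

\begin{lem}\label{recip}
If $bc\equiv-1\pmod p$, then
$$G(c)\equiv c^w\,\Phi(\{0,\infty\},X^w)-\chi(p)^{-1}s(b)\pmod{p\Oo_F}.$$
Consequently any matrix $(G(Nmn))_{m,n}$, with $m,n$ positive and prime to $p$,
has rank at most $\#R^{\pm}(f)+1$ modulo $\PP$.
\end{lem}
\begin{proof}
Choose $a$ with $\gamma=\mat{a}{b}{c}{p}\in\Gamma_0(N)$. Then
$\gamma\{0,-p/c\}=\{b/p,\infty\}$ and $Y^w|\gamma=(cX+pY)^w$. By
(\ref{gamma0}),
$$s(b)=\chi(p)\big(\Phi(\{0,\infty\},(cX+pY)^w)-G(c)\big),$$
and the congruence follows. Together with (\ref{fourier}), it expresses $G(c)$
modulo $\PP$ as a linear combination of the functions $c^w$ and $c^j$ with
$j\in R^{\pm}(f)$. Each of these contributes a matrix of rank one.
\end{proof}

Now we compute $G(c)$ as a complex number. Recall the classical bounds
$$a_n\ll n^{k/2},\qquad\sum_{n\le V}a_ne(nx)\ll V^{k/2}\log2V,$$
the second one being uniform in $x\in\mathbb R$ \cite[Chapter 5]{Iw}. Since
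$k\ge3$, partial summation shows that
$$\Ee(x)=\sum_{n\ge1}a_nn^{1-k}e(nx)$$
converges uniformly, and that the terms with $n>V$ contribute $O(V^{-1/3})$.
Integrating term by term from $x+iy$ and letting $y\to0$, we get for
$x\in\Q$
$$\int_x^{\infty}f(z)(z-x)^w\,dz=w!\,(i/2\pi)^{w+1}\,\Ee(x).$$
Therefore $G(c)=c^wH(p/c)$, where
$$H(x)=\frac{w!\,(i/2\pi)^{w+1}}{2\Omega}\big(\Ee(-x)\pm(-1)^w\Ee(x)\big).$$
The function $H$ does not depend on $p$, and for $V\ge1$ we have
\begin{equation}\label{trunc}
H(x)=\sum_{0<|\nu|\le V}h_{\nu}e(\nu x)+O(V^{-1/3}),\qquad
h_1\neq0,\quad h_{\nu}\ll|\nu|^{-1/2}.
\end{equation}

\begin{lem}\label{expsum}
Let $A\ge3$ be an integer and $\rho=(A+1)^{-2}$. If $C\ge2$ is an integer and
$Z$ is a real number with $C^3\le|Z|\le C^A$, then
$$\sum_{C<n\le2C}e(Z/n)\ll_AC^{1-\rho}.$$
\end{lem}
\begin{proof}
By \cite[Theorem 1]{HB}, if $l\ge3$ and a real function $g$ has a continuous
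$l$-th derivative with $|g^{(l)}|\asymp\lambda$ on an interval of length $C$,
then the sum of $e(g(n))$ over this interval is
$$\ll_{l,\varepsilon}C^{1+\varepsilon}\Big(\lambda^{\frac1{l(l-1)}}
+C^{-\frac1{l(l-1)}}+C^{-\frac2{l(l-1)}}\lambda^{-\frac2{l^2(l-1)}}\Big).$$
Choose $l$ with $C^{l-1}\le|Z|<C^l$, so that $4\le l\le A+1$. For $g(x)=Z/x$
we can take $\lambda=|Z|C^{-l-1}\in[C^{-2},C^{-1}]$. Each of the three terms is
then at most $C^{-1/l(l-1)}$, and $1/l(l-1)>\rho$.
\end{proof}

\begin{prop}\label{high}
If $k\ge3$ and $p$ is large, then $\#R^{\pm}(f)\ge p^{(8dk)^{-3}}$.
\end{prop}
\begin{proof}
Put
$$C=\lfloor p^{1/(4dk)}\rfloor,\quad A=4dk+3,\quad\rho=(A+1)^{-2},\quad
V=C^{\rho},\quad M=C^{\rho/4}.$$
Let $r$ be the number of integers in $(M/2,M]$. For two such integers $m,m'$,
consider
$$T(m,m')=\frac1C\sum_{C<n\le2C}H\Big(\frac p{Nmn}\Big)\,
e\Big(-\frac p{Nm'n}\Big).$$
When we insert (\ref{trunc}), the term of index $\nu$ gives the sum of Lemma
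\ref{expsum} with
$$Z=\frac pN\Big(\frac{\nu}m-\frac1{m'}\Big).$$
We have $Z=0$ only if $m=\nu m'$, that is, only if $\nu=1$ and $m=m'$. In all
other cases $p/(NM^2)\le|Z|\le p(V+1)$, so $C^3\le|Z|\le C^A$ for large $p$.
Hence
$$T(m,m')=h_1\delta_{m,m'}+O(V^{1/2}C^{-\rho}+V^{-1/3})
=h_1\delta_{m,m'}+O(C^{-\rho/3}).$$
Since $r\le C^{\rho/4}$, the matrix $T$ is diagonally dominant for large $p$.
So the matrix $(H(p/Nmn))$, with $M/2<m\le M$ and $C<n\le2C$, has rank $r$. The
same holds for $(G(Nmn))$, which is obtained from it by scaling rows and
columns.

By Lemma \ref{height}, the conjugates of $G(Nmn)$ are bounded by some
$B\ll C^{2w+1}$. For large $p$ we get $rB\le C^{2k}$, and so $(rB)^{2d}\le p$.
Lemmas \ref{minor} and \ref{recip} now give
$$\#R^{\pm}(f)+1\ge r/2\gg p^{\rho/(16dk)}.$$
Finally $A+1\le16dk/3$, so that $\rho/(16dk)>(8dk)^{-3}$.
\end{proof}

\section{The remaining weight}

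For $k=2$ the series $\Ee$ is not available, but now the numbers $s^{\pm}(b)$
are themselves small.

\begin{prop}\label{two}
If $k=2$ and $p$ is large, then $\#R^{\pm}(f)\gg p^{1/(6d)}$.
\end{prop}
\begin{proof}
Put $I(b)=\int_{b/p}^{\infty}f(z)\,dz$ and
$(Nz^2)^{-1}f(-1/Nz)=\sum\tilde a_ne(nz)$. We have
$|\tilde a_n|=|a_n|\ll n^{1/2+\varepsilon}$. Given $b$ prime to $p$, choose
$\gamma=\mat{a}{b}{Nb'}{p}\in\Gamma_0(N)$, so that $Nbb'\equiv-1\pmod p$. The
map $z\mapsto-1/(N\gamma^{-1}z)$ sends $b/p+iy$ to $b'/p+i/(Np^2y)$. Splitting
the integral at $b/p+iy$, we obtain
$$-2\pi i\,I(b)=\sum_{n\ge1}\frac{a_n}n\,e\Big(\frac{nb}p\Big)e^{-2\pi ny}
-\chi(p)\sum_{n\ge1}\frac{\tilde a_n}n\,e\Big(\frac{nb'}p\Big)
e^{-2\pi n/(Np^2y)}.$$
Take $y=p^{-3/2}$. For $u\in\F_p^*$ put
$\widehat I(u)=p^{-1}\sum_{b=1}^{p-1}I(b)e(-ub/p)$. Orthogonality in the first
sum, and Weil's bound for Kloosterman sums in the second, give
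$$-2\pi i\,\widehat I(u)=\sum_{n\equiv u\ (p)}\frac{a_n}n\,e^{-2\pi ny}
+O(p^{-1/5}).$$
The terms with $n\ge p^{1/2}$ also contribute $O(p^{-1/5})$.

Let $M=p^{1/(6d)}$, let $m,m'$ be integers in $(M/2,M]$, and take
$u=\pm m'/m$. For large $p$, a positive integer $n<p^{1/2}$ with $n\equiv u$
must satisfy $nm=\pm m'$. This happens only for the plus sign, $n=1$ and
$m=m'$. Thus
$$\frac1p\sum_{b=1}^{p-1}s^{\pm}(mb)\,e\Big(-\frac{m'b}p\Big)
=\frac{\widehat I(m'/m)\pm\widehat I(-m'/m)}{2\Omega^{\pm}}
=\frac{i\,\delta_{m,m'}}{4\pi\Omega^{\pm}}+O(p^{-1/5}).$$
As $M\le p^{1/6}$, diagonal dominance shows that the rows of the matrix
$(s^{\pm}(mb))_{m,b}$ are linearly independent. By Lemma \ref{height} the
conjugates of its entries are $O(\log p)$, so by Lemma \ref{minor} its rank
modulo $\PP$ is $\gg M$. By (\ref{fourier}) this rank is at most
$\#R^{\pm}(f)$.
\end{proof}

Propositions \ref{high} and \ref{two} give our first main result.

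\begin{thm}\label{A}
Let $f$ be a newform of weight $k\ge2$, of any level and character, with Hecke
field of degree $d$. For all large $p$, every place $\PP$ above $p$ and each
sign,
$$\#R^{\pm}(f)\ge p^{\eta},\qquad\eta=(8dk)^{-3}.$$
\end{thm}

\section{The three term relation}

\subsection{Modular symbols with few monomials}

In this subsection $n$ is an integer with $0<n<p$.

\begin{lem}\label{wronski}
Let $g_i=x^{a_i}(1-x)^{b_i}\in\F[x]$ for $1\le i\le m$, and suppose that
$c_i=n-a_i-b_i\ge0$. If the family $(g_i)$ is linearly dependent, but every
proper subfamily is independent, then
$$\min_ia_i+\min_ib_i+\min_ic_i\ge n-\binom{m-1}2 .$$
\end{lem}
\begin{proof}
Any $m-1$ of the $g_i$ form a basis of the same space. So their Wronskian $W$ is
independent of the omitted index, up to a non-zero scalar. This space has a
basis whose degrees are distinct and less than $p$. The leading coefficient of
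the Wronskian of that basis is a non-zero multiple of the Vandermonde
determinant of the degrees, so $W\ne0$.

Put $Q=\binom{m-1}2$. Omitting a suitable index each time, we find
$$\operatorname{ord}_0W\ge\sum a_i-\min a_i-Q,\qquad
\operatorname{ord}_1W\ge\sum b_i-\min b_i-Q,$$
$$\deg W\le(m-1)n-\sum c_i+\min c_i-Q .$$
Now use $\operatorname{ord}_0W+\operatorname{ord}_1W\le\deg W$ and
$\sum(a_i+b_i+c_i)=mn$.
\end{proof}

Let $U$ be a left $\F[\Gamma]$-module, and let $\Gamma$ act on $V_n(\F)$ on the
left by $\gamma P=P|\gamma^{-1}$. A modular symbol with values in
$U\otimes V_n(\F)$ is an additive, $\Gamma$-equivariant function on paths
between cusps.

\begin{prop}\label{sparse}
Let $\Psi$ be a modular symbol with values in $U\otimes V_n(\F)$. Suppose that
at most $t$ monomials have a non-zero coefficient in $\Psi(\{0,\infty\})$, and
that $9t^2\le n$. Then there is a $\Gamma$-equivariant map
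$B:\mathbb P^1(\Q)\to U\otimes V_n(\F)$ with $\Psi(\{r,r'\})=B(r')-B(r)$.
\end{prop}
\begin{proof}
For a cusp $r$, let $\ell_r$ be a primitive integral linear form vanishing at
$r$. By equivariance, for every Farey edge $\{r,r'\}$ the value
$\Psi(\{r,r'\})$ involves at most $t$ of the monomials
$\ell_r^a\ell_{r'}^{n-a}$. We say that such a monomial is attached to $r$ if
$a>n/2$, and to $r'$ if $a<n/2$.

Let $r,r',r''$ be the vertices of a Farey triangle. Then
\begin{equation}\label{three}
\Psi(\{r,r'\})+\Psi(\{r',r''\})+\Psi(\{r'',r\})=0 .
\end{equation}
Consider the family of at most $3t$ monomials occurring on the three sides, and
a minimal dependent subfamily, with $m$ members. The monomials of one side are
independent, so the subfamily meets at least two sides. After a change of
coordinates the three linear forms become $x$, $1-x$ and $1$ up to sign, and
Lemma \ref{wronski} applies. Two of its three minima are zero, so the third is
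at least $n-\binom{m-1}2>n/2$. Hence all the members of the subfamily are
attached to the same vertex.

The linear relations in a finite family are spanned by those supported on
minimal dependent subfamilies. Applying linear forms on $U$ to (\ref{three}), we
conclude that every monomial occurring in it is attached to a vertex, and that
the terms attached to each vertex have sum zero.

We may therefore write $\Psi(\{r,r'\})=B(r';r)-B(r;r')$ for every Farey edge,
where $B(r';r)$ is the part of $\Psi(\{r,r'\})$ attached to $r'$. This is
compatible with reversing the edge and with the action of $\Gamma$. The part of
(\ref{three}) attached to $r'$ says that $B(r';r)=B(r';r'')$. Any two Farey
neighbours of $r'$ are joined by a chain of triangles with vertex $r'$. So
$B(r'):=B(r';r)$ does not depend on $r$. The Farey edges generate all paths, and
the result follows.
\end{proof}

\subsection{Closed sets of newforms}

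\begin{definition}
A finite set $\Ff$ of newforms of weight $k$ is closed if there is a non-zero
cusp form $h$ on a congruence subgroup such that every $h|_k\gamma$,
$\gamma\in\Gamma$, is a $\Qb$-linear combination of forms $f(uz)$ with
$f\in\Ff$ and $u\in\Q_{>0}$.
\end{definition}

\begin{lem}\label{twists}
If $f$ has level $N$, the newforms attached to the twists of $f$ by the
Dirichlet characters modulo $N$ form a closed set.
\end{lem}
\begin{proof}
Take $h=f$. Each $f|_k\gamma$ lies in $S_k(\Gamma(N))$ and has algebraic Fourier
coefficients. The substitution $z\mapsto Nz$ identifies this space with
$S_k(\Gamma_0(N^2)\cap\Gamma_1(N))$. So $f|_k\gamma$ is uniquely a $\Qb$-linear
combination of forms $f'(vz/N)$, where $v\mid N^2$ and $f'$ is a newform whose
character is defined modulo $N$.

For a prime $l\equiv1\pmod N$, the operator $T_l$ on $S_k(\Gamma(N))$ is defined
by the matrices of determinant $l$ congruent to $1$ modulo $N$. This set is
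stable under conjugation by $\Gamma$, so $T_l$ commutes with $\Gamma$. It acts
on $f$ by $a_l(f)$ and on $f'(vz/N)$ by $a_l(f')$. Hence every $f'$ which occurs
has $a_l(f')=a_l(f)$ for all such $l$.

The Galois representations of $f$ and $f'$ are irreducible \cite{Ri}. By
Chebotarev's theorem they become isomorphic over $\Q(\mu_N)$. The abelian group
$\mathrm{Gal}(\Q(\mu_N)/\Q)$ has an eigenvector in the space of homomorphisms
between their restrictions, and so $f'$ is a twist of $f$ by a character modulo
$N$.
\end{proof}

\begin{thm}\label{B}
Let $\Ff$ be a closed set of newforms of weight $k\ge3$. For all large $p$ and
every place $\PP$ above $p$,
$$\#\bigcup_{f\in\Ff}R(f)\ \ge\ \frac{\sqrt p}{3k}.$$
\end{thm}
\begin{proof}
Let $h$ be as in the definition, and denote the union by $R$. Choose $L\ge1$
such that $h$ is invariant under $\Gamma(L)$ and $Lu\in\Z$ for all the finitely
many $u$ which occur.

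By the Eichler--Shimura theorem, the cocycle
$\gamma\mapsto\langle h,\{\infty,\gamma\infty\},\cdot\,\rangle$ on $\Gamma(L)$
is not a coboundary. Hence there is a $\Qb$-linear map $\xi:\C\to\Qb$ such that
$$z(\gamma)=\xi\langle h,\{\infty,\gamma\infty\},\cdot\,\rangle
\in\mathrm{Hom}(V_w(\Z),\Qb)$$
is not a coboundary either. As $\Gamma(L)$ is finitely generated, this says that
a fixed finite system of linear equations over a number field has no solution.
So for large $p$ the cocycle $z$ is not a coboundary modulo $\PP$. For large $p$
we also have $p>w$ and $p\nmid L$, the numbers $u$ are $p$-adic units, and the
following are $\PP$-integral: all the $\xi\langle h|_k\gamma,D,P\rangle$, the
images under $\xi$ of the periods of the forms in $\Ff$, and the coefficients
which express the $h|_k\gamma$ in terms of the $f(uz)$.

\emph{Construction of a modular symbol.} Let $\mathcal M$ be the set of integer
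matrices of determinant $p$, and $\mathcal Y$ the set of matrices of determinant
$p$ over $\Z/L$. For $\delta\in\mathcal M$ put $\delta^*=p\delta^{-1}$. For
$y\in\mathcal Y$ we have $y\delta^{-1}\in SL_2(\Z/L)$, so we can define
$$[\delta,D,y,P]=\xi\langle h|_k\,y\delta^{-1},\ \delta D,\ P|\delta^*\rangle
\bmod\PP .$$
By (\ref{equiv}) this depends only on the coset $\Gamma\delta$. Directly from
the definition,
$$[\delta,\gamma D,y,P]=[\delta\gamma,D,y\gamma,P|\gamma]
\qquad(\gamma\in\Gamma).$$
Let $e_{\delta}=(\alpha X+\beta Y)^{p-1}$, where $(\alpha,\beta)$ is any
non-zero row of $\delta$ modulo $p$. It depends only on $\Gamma\delta$, and
$e_{\delta\gamma}=e_{\delta}|\gamma$.

Let $U$ be the space of maps $m:\mathcal Y\times V_w(\Z)\to\F$ which are
additive in the second variable, with the action
$(\gamma m)(y,P)=m(y\gamma,P|\gamma)$. The identities above show that
$$\Psi(D)(y,P)=\sum_{\delta\in\Gamma\backslash\mathcal M}
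[\delta,D,y,P]\,e_{\delta}$$
is a modular symbol with values in $U\otimes V_{p-1}(\F)$. The group
$\Gamma(Lp)$ acts trivially on this module.

\emph{Counting its monomials.} Take the representatives
$\delta_{\infty}=\mat{p}{0}{0}{1}$ and $\delta_a=\mat{1}{a}{0}{p}$ for
$a=0,L,\dots,(p-1)L$. Modulo $p$ we have
$$e_{\delta_{\infty}}=Y^{p-1},\qquad
e_{\delta_a}=\sum_{j=0}^{p-1}(-a)^jX^{p-1-j}Y^j,\qquad
P|\delta_a^*\equiv P(-a,1)Y^w,$$
and the form $h'=h|_k\,y\delta_a^{-1}$ does not depend on $a$. So for
$0<j<p-1$ and $0\le v\le w$, the coefficient of $X^{p-1-j}Y^j$ in
$\Psi(\{0,\infty\})(y,X^vY^{w-v})$ is
$$\sum_{a\ne0}(-a)^{j+v}\,\xi\Big(\int_{a/p}^{\infty}h'(z)\,dz\Big)\bmod\PP .$$
Now $\int_{a/p}^{\infty}f(uz)\,dz=u^{-1}\int_{ua/p}^{\infty}f(z)\,dz$, and the
integers $ua$ with $a\neq0$ run through the non-zero classes modulo $p$. Hence
this coefficient is an $\F$-linear combination of the reductions of the
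$\Lambda_{j+v}(f)$ with $f\in\Ff$. It vanishes unless $j+v\in R$. It follows
that $\Psi(\{0,\infty\})$ has at most
$$t=(k-1)\,\#R+2$$
monomials. We claim that $9t^2>p-1$. This implies the theorem for large $p$.

\emph{Proof of the claim.} Suppose that $9t^2\le p-1$. By Proposition
\ref{sparse}, $\Psi(D)=0$ for all $D=\{r,\gamma r\}$ with
$\gamma\in\Gamma(Lp)$. A non-zero vector of $\F_p^2$ is a zero of exactly one
$e_{\delta}$, and all the others take the value $1$ on it. Evaluating
$\Psi(D)(y,P)=0$ on these vectors, we see that $[\delta,D,y,P]$ does not depend
on $\delta$. Take $P=Y^w$. Since $w\ge1$ we have
$P|\delta_{\infty}^*\equiv0\pmod p$, and so $[\delta_0,D,y,Y^w]=0$.

As $\delta_0\Gamma(Lp)\delta_0^{-1}\supset\Gamma(Lp^2)$, we obtain
$$\xi\langle h|_k\sigma,\{r,\gamma r\},Y^w\rangle\equiv0\pmod\PP$$
for all $\sigma\in\Gamma$, $\gamma\in\Gamma(Lp^2)$ and all cusps $r$. By
(\ref{equiv}) and the normality of $\Gamma(Lp^2)$, we may replace $Y^w$ by any
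of its $\Gamma$-translates. These span $V_w(\F_p)$ because $w<p$. Thus the
reduction $\bar z$ of $z$ vanishes on $\Gamma(Lp^2)$.

On $\Gamma(Lp)$ the cocycle $\bar z$ is a homomorphism, and it does not change
if the base point $\infty$ is replaced by another cusp. So it vanishes on the
unipotent elements of $\Gamma(Lp)$. These generate
$\Gamma(Lp)/\Gamma(Lp^2)\cong\mathfrak{sl}_2(\F_p)$. Hence $\bar z$ comes from a
cocycle on $\Gamma(L)/\Gamma(Lp)\cong SL_2(\F_p)$. This cocycle vanishes on the
Sylow $p$-subgroup generated by $\mat{1}{L}{0}{1}$, since this matrix fixes
$\infty$. It is therefore a coboundary, which is a contradiction.
\end{proof}

By Lemma \ref{twists} we obtain the following.

\begin{cor}\label{Bcor}
Let $f$ be a newform of weight $k\ge3$ and level $N$. For all large $p$ and
every $\PP$ above $p$, at least $\sqrt p/3k$ classes $j$ are regular for some
twist of $f$ by a character modulo $N$. If $N=1$, then
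$\#R(f)\ge\sqrt p/3k$.
\end{cor}

\section{Iwasawa theory}

So far we have made no assumption on the reduction of $f$ at $p$. Suppose now
that $a_p$ is a $\PP$-adic unit, and let $\alpha$ be the unit root of
$x^2-a_px+\chi(p)p^{k-1}$. The measures of Mazur, Tate and Teitelbaum
\cite{MTT} on $\Z_p^*$ are given by
$$\mu^{\pm}(b+p^n\Z_p)=\alpha^{-n}\Phi^{\pm}(\{b/p^n,\infty\},Y^w)
-\chi(p)p^{w}\alpha^{-n-1}\Phi^{\pm}(\{b/p^{n-1},\infty\},Y^w).$$
The $j$-th branch of the $p$-adic $L$-function of $f$ is the integral power
series
$$\mathcal L_j(f,T)=\int_{\Z_p^*}\omega^j(x)\,(1+T)^{\log_px/\log_p(1+p)}\,
d\mu^{\pm}(x),\qquad\pm=(-1)^j .$$

\begin{cor}
For all large $p$ and every $\PP$ above $p$ at which $f$ is ordinary, at least
$p^{\eta}-1$ branches $\mathcal L_j(f,T)$ of each parity have $\mu=\lambda=0$.
If $k\ge3$ and $\{f\}$ is closed, at least $\sqrt p/3k-1$ branches have
$\mu=\lambda=0$. All the values of these branches, in particular those at
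non-critical integers, are units.
\end{cor}
\begin{proof}
For $j\ne0$ we have $\mathcal L_j(f,0)=\alpha^{-1}\Lambda_j(f)$. Apply Theorems
\ref{A} and \ref{B}.
\end{proof}

We return to the curve $E$ over $K$ of the introduction. Let $n\ge1$, and let
$f_n$ be the newform of weight $n+1$ of the primitive character attached to
$\overline{\varphi}^n$. Its Hecke field is contained in $K$. Let $p$ be a large
prime which splits in $K$, and put $\p=\PP\cap\Oo_K$. Write
$K_{\infty}=K(E[p^{\infty}])$ and
$\mathcal G=\mathrm{Gal}(K_{\infty}/K)\cong\Delta\times\Z_p^2$, where
$\Delta\cong(\F_p^*)^2$. Let $\kappa_1,\kappa_2:\mathcal G\to\Z_p^*$ give the
action on $E[\p^{\infty}]$ and $E[\overline{\p}^{\infty}]$. They are the
$p$-adic characters attached to $\varphi$ and $\overline{\varphi}$, and
$\kappa_1\kappa_2$ is the cyclotomic character. Let $\mathfrak X$ be the Galois
group over $K_{\infty}$ of its maximal abelian pro-$p$ extension unramified
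outside $\p$.

We use two known results.
\begin{enumerate}
\item[(I)] Let $\epsilon=\kappa_1\kappa_2^{1-n}\omega^j$ with $j\ne0$. The Katz
measure whose tame conductor is that of $\epsilon$ takes on $\epsilon$ the value
$$\tau(\omega^j)\,(2\pi)^{n-1}\,\Omega_E^{-n}\,L(f_n,\omega^{-j},1)$$
up to a $p$-adic unit, where $\Omega_E$ is a fixed complex period of $E$. This
number is algebraic \cite[II.4.14, II.6.7]{dS}.
\item[(II)] For a non-trivial character $\theta$ of $\Delta$, the
$\theta$-branch of the Katz measure whose tame conductor is that of $\theta$
generates the characteristic ideal of $\mathfrak X^{\theta}$. The module
$\mathfrak X$ has no non-zero pseudo-null submodule
(\cite[Theorems 4.1, 5.3]{Ru}, \cite[III.1]{dS}).
\end{enumerate}

\begin{thm}\label{C}
Let $a\ne b$ be integers, $n=|a-b|$, and let $p$ be a large prime which splits
in $K$. Let $S$ be the set of primes of $K$ dividing $p$ or the conductor of
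$E$. For at least $p^{(16n+16)^{-3}}$ classes modulo $p-1$, and for every
integer $m$ in such a class, the module $T=\Z_p(\kappa_1^a\kappa_2^b)(m)$ has
the property that
$$H^2(\Oo_K[1/S],T)\longrightarrow\bigoplus_{v\in S}H^2(K_v,T)$$
is injective. If $n\ge2$ and $\{f_n\}$ is closed, this holds for at least
$\sqrt p/(3n+3)-1$ classes.
\end{thm}
\begin{proof}
Exchanging the two primes above $p$ if necessary, we may suppose $b>a$. Shifting
$m$, we may then suppose $(a,b)=(0,n)$.

By (\ref{birch}), the number in (I) is
$-i\,\Lambda_j(f_n)\,(2\pi)^n\Omega^{\pm}/\Omega_E^n$. By Theorem \ref{A} some
$\Lambda_j(f_n)$ of each parity is non-zero. So the two numbers
$(2\pi)^n\Omega^{\pm}/\Omega_E^n$ are algebraic. They do not depend on $p$, and
so they are units for large $p$.

Let $0\ne j\in R(f_n)$ and $\theta=\epsilon|_{\Delta}$. This character is
non-trivial because $p-1\nmid n$. By (I) the $\theta$-branch of the Katz measure
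has a unit value, so it is a unit. By (II) we get $\mathfrak X^{\theta}=0$.

Let $m\equiv-j\pmod{p-1}$ and $W=\mathrm{Hom}(T,\mu_{p^{\infty}})$. Then
$\Delta$ acts on $W$ through $\theta$, and so $H^1(\mathcal G,W)=0$. Hence the
everywhere locally trivial classes in $H^1(\Oo_K[1/S],W)$ inject into
$\mathrm{Hom}_{\mathcal G}(\mathfrak X,W)=0$. By Poitou--Tate duality the map in
the statement is injective. The number of such $j$ is bounded below by Theorems
\ref{A} and \ref{B}, with $k=n+1$ and $d\le2$.
\end{proof}

When $a+b+2m\ne2$ the local groups are finite, for weight reasons. So for these
twists $H^2(\Oo_K[1/S],T)$ is finite and is detected by the local groups, with
no regularity assumption on $p$.

\section{Some explicit examples}

Every newform of level one is closed by itself. For instance, Ramanujan's form
of weight $12$ has at least $\sqrt p/36$ regular classes $j$ for all large $p$.

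Let $E$ be the curve $y^2=x^3+1$ over $K=\Q(\sqrt{-3})$, and put
$\mathfrak m=2\sqrt{-3}\,\Oo_K$. Then $\varphi((\beta))=\beta$ for
$\beta\equiv1\pmod{\mathfrak m}$. We claim that $\{f_n\}$ is closed for every
$n\ge1$.

For the quadratic form $N\beta/6$, the lattice $\mathfrak m$ is even and its
dual is $\Oo_K$. By the transformation formula for theta series
\cite[Chapter 10]{Iw}, the forms
$$\Theta_g(z)=\sum_{\beta\in\Oo_K}g(\beta)\,\overline{\beta}^{\,n}\,
e(N\beta\cdot z/6),\qquad g:\Oo_K/\mathfrak m\to\Qb,$$
make up a space which is stable under $\Gamma$ in weight $n+1$. Averaging over
the units, we may assume that $g(\zeta\beta)=\zeta^ng(\beta)$ for all
$\zeta\in\Oo_K^*$. We have $\Oo_K/\mathfrak m=\F_4\times\F_3$, and $\Oo_K^*$
maps isomorphically onto $\F_4^*\times\F_3^*$. Let $g_0$ be the primitive
character attached to $\zeta\mapsto\zeta^n$. The functions $g$ in question are
spanned by the products of $g_0$ with the characteristic function of
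$\beta_0\Oo_K$, where $\beta_0$ divides $2\sqrt{-3}$ and is prime to the
conductor of $g_0$. For such a product, $\Theta_g(z)$ is a non-zero algebraic
multiple of $f_n(N\beta_0\cdot z/6)$. This proves the claim.

So the bound $\sqrt p/(3n+3)-1$ of Theorem \ref{C} holds for all the characters
$\varphi^a\overline{\varphi}^b$ of this curve with $n=|a-b|\ge2$.

For the curve $y^2=4x^3-4x$ over $\Q(i)$, which is the example in \cite{Ba}, the
same argument applies when $n$ is even. We take $\mathfrak m=2\Oo_K$ and the
form $N\beta/4$. The orbits of the units on $\Oo_K/\mathfrak m$ are $\{0\}$,
$\{1+i\}$ and $\{1,i\}$. The resulting theta series are spanned by $f_n(z/4)$ if
$n\equiv2\pmod4$, and by $f_n(z/4)$, $f_n(z/2)$ and $f_n(z)$ if $4\mid n$. For
odd $n$ we have Theorem \ref{A} and Corollary \ref{Bcor}.

\end{document}
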